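# The internal energy of the Sherrington–Kirkpatrick model fluctuates on the scale $N^{1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The total internal energy of the low-temperature SK model has been predicted to fluctuate from sample to sample on the scale $N^{1/6}$, as the free energy does. We prove that this prediction is false, and we find the correct order. In zero field and with Gaussian couplings, the fluctuations are at most of order $N^{1/2}$ at every temperature. Averaged over any interval of temperatures in the spin glass phase, they are at least of order $N^{1/2}$. The proof shows that smaller fluctuations would allow a single state to be followed through a finite change of temperature, at a cost in free energy which the Parisi solution forbids.

## 1. Introduction

Let $g=(g_{ij})_{i<j\le N}$ be independent standard Gaussian couplings. For $\sigma\in\{\pm1\}^N$ the Sherrington–Kirkpatrick (SK) model [1] is defined by
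$$H(\sigma)=\frac1{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j,\qquad F(\beta)=\log\sum_\sigma e^{\beta H(\sigma)},\qquad U(\beta)=F'(\beta)=\langle H\rangle_\beta .$$
Up to a sign, $U$ is the total internal energy. The spin glass phase is $\beta>1$.

Aspelmeier, Billoire, Marinari and Moore [2] proposed that a system of $N$ spins uses about $N^{1/6}$ steps of replica symmetry breaking. They inferred that both $F$ and $U$ fluctuate between samples on the scale $N^{1/6}$, and their simulations were compatible with this. For $F$ the prediction is now a theorem. Aronow and Lopatto [3] placed its variance between $N^{4/15}$ and $N^{7/15}$, and two preprints of OpenAI [4] show that it is asymptotic to $c_\beta N^{1/3}$. We know of no rigorous lower bound for $U$ in this phase. We shall prove that it behaves quite differently.

**Theorem.**

(a) *For all $N$ and $\beta$, $\operatorname{Var}U(\beta)\le (N-1)/2$.*

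(b) *For every $\beta_0>1$ there are $c,\Delta_0>0$ such that, for $0<\Delta\le\Delta_0$,*
$$\liminf_{N\to\infty}\ \frac1{\sqrt N}\int_{\beta_0}^{\beta_0+\Delta}E\,|U(\beta)-EU(\beta)|\,d\beta\ \ge\ c\,\Delta^2 .$$

Thus $\int_I\operatorname{Var}U\,d\beta$ has exactly the order $N$ for every bounded interval $I\subset(1,\infty)$. For all large $N$, a fixed positive fraction of the temperatures in $I$ have fluctuations of order $N^{1/2}$. By Fatou's lemma, $I$ also contains a set of positive measure of fixed temperatures at which $\limsup N^{-1/2}E|U-EU|>0$. Part (a) is a direct use of a log-concavity argument from [3]. The new result is (b).

The mechanism is chaos in temperature. Krzakala and Martin [5] explained how states with nearly equal free energies but very different entropies produce such chaos. For the SK model, Rizzo and Crisanti [6] found by the replica method that a nonzero overlap between two temperatures has a cost quadratic in their difference. Chaos at fixed distinct temperatures was proved by Panchenko [7] for generic mixed models, and by Aronow and Lopatto [8] for the SK model. These results do not determine the size of the fluctuations of $U$.

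Sec. 2 collects the tools and states two free energy bounds. The theorem is deduced from them in Sec. 3, and they are proved in Secs. 4 and 5. Two estimates on the Parisi solution are left to the appendices.

## 2. Theoretical framework

We fix $\beta_0>1$ and keep all inverse temperatures in a small neighbourhood $V$ of it. Constants $c,C>0$ depend only on $\beta_0$. We write $G_\beta$ for the Gibbs measure, or $G_{g,\beta}$ when the couplings matter, and $R(\sigma,\tau)=\sigma\cdot\tau/N$ for the overlap. With $\phi(\sigma)=(\sigma_i\sigma_j/N)_{i<j}$ we have
$$H=\sqrt N\,g\cdot\phi,\qquad \phi(\sigma)\cdot\phi(\tau)=\tfrac12(R^2-1/N).$$

### The Parisi solution

We use the time $s=\beta^2q$ and fix $S>\sup_V\beta^2$. For nondecreasing $x:[0,S]\to[0,1]$, let $\Phi^x$ solve
$$\partial_s\Phi+\tfrac12(\Phi''+x\Phi'^2)=0,\qquad \Phi(S,y)=\log2\cosh y, \tag{1}$$
where primes denote $y$-derivatives. The limit of $EF/N$ is
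$$P(\beta)=\min_x\Big\{\Phi^x(0,0)-\frac{S-\beta^2}2-\frac1{2\beta^2}\int_0^{\beta^2}s\,x(s)\,ds\Big\}, \tag{2}$$
the minimum being over $x$ equal to $1$ on $[\beta^2,S]$. The minimizer is $x_\beta(s)=\mu_\beta([0,s/\beta^2])$, where $\mu_\beta$ is the Parisi measure. We put $\Phi_\beta=\Phi^{x_\beta}-(S-\beta^2)/2$.

The following facts are standard [9, 10]. The function $\Phi$ is even, $|\Phi'|\le1$, $0<\Phi''\le1$, and each higher $y$-derivative is bounded uniformly in $x$. Along the diffusion $dX=x\Phi'\,ds+dB$, $X_0=0$, the process $M_s=\Phi'(s,X_s)$ is a martingale, and
$$d\Phi''=\Phi'''\,dB-x\Phi''^2\,ds. \tag{3}$$
At the minimizer, $EM_s^2=s/\beta^2$ whenever $s/\beta^2\in\operatorname{supp}\mu_\beta$.

We also use three recent theorems.

* **(F1)** For $\beta>1$, $\mu_\beta$ has support $[0,q_\beta]$ with $0<q_\beta<1$, and a smooth density on $(0,q_\beta)$ [11].
* **(F2)** $0\le P(\beta)-EF(\beta)/N\le C\beta N^{-1/2}$ with an absolute constant $C$ [3, Theorem 1.1].
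* **(F3)** The disorder-averaged overlap array of independent Gibbs samples converges to $(\epsilon_k\epsilon_l\,\mathcal U_{kl})$. Here the $\epsilon_k$ are independent fair signs, and $\mathcal U$ is the ultrametric Ruelle array with $\mathcal U_{12}\sim\mu_\beta$. Given the first $n$ samples, the law of $\mathcal U_{1,n+1}$ is at least $\mu_\beta/n$ [8, Theorems 1.1 and 1.2].

By (F1) we can differentiate $EM_s^2=s/\beta^2$ twice. This gives
$$E\Phi''^2=\beta^{-2},\qquad x_\beta=\frac{E\Phi'''^2}{2E\Phi''^3}\qquad(0\le s<\beta^2q_\beta), \tag{4}$$
and in particular $x_\beta(0)=0$. We set
$$c_1=\tfrac12\int q^2\,d\mu_{\beta_0},\qquad u_0=\sqrt{c_1}/16,\qquad s_0=10u_0\beta_0^2<\beta_0^2q_{\beta_0}.$$

**Lemma 1** (proved in Appendix A). *If $V$ is small, then for $\beta\in V$ we have $\beta^2q_\beta>s_0$ and $x_\beta(u_0/2)\ge c$, and $x_\beta$ and its derivative are $C$-Lipschitz on $[0,s_0]$. For $\beta_1,\beta_2\in V$ at distance $\Delta$, $s\le s_0$ and $1\le k\le4$,*
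$$|x_{\beta_1}-x_{\beta_2}|(s)+|\partial_y^k(\Phi_{\beta_1}-\Phi_{\beta_2})|(s,y)\le C\Delta,\qquad |\Phi'_{\beta_1}-\Phi'_{\beta_2}|(0,y)\le C\Delta\operatorname{sech}^2y .$$
*Moreover $c\operatorname{sech}^2y\le\Phi_\beta''\le C\operatorname{sech}^2y$ at all times, and $\beta\mapsto x_\beta$ is continuous in $L^1$.*

The function $\beta(1-E\langle R^2\rangle_\beta)=2EU/N$ is monotone and has a continuous limit, so it converges locally uniformly. Hence $E\langle R^2\rangle_\beta\ge c_1$ on $V$ for large $N$.

### Constrained replicas

Take $n$ replicas at inverse temperatures $\beta_1,\dots,\beta_n$, and an attainable overlap matrix $Q$. Let $Z(Q)$ be the sum of $\exp\sum_j\beta_jH(\sigma^j)$ over the $n$-tuples with overlaps $Q$, and let $f_N(Q)=N^{-1}E\log Z(Q)$. The Guerra–Toninelli interpolation [12] gives $f_{kN}(Q)\ge f_N(Q)$ for integers $k\ge1$.

Guerra's bound for coupled replicas [13, 14] is as follows. Let $Y(t)$ be an $n$-dimensional Gaussian martingale whose covariance $\Sigma(t)$ increases from $0$ to $(\beta_j\beta_kQ_{jk})$. Give its increments nondecreasing *levels* $m(t)\in[0,1]$, and let $O(\epsilon)=\sum_{j<k}\lambda_{jk}\epsilon_j\epsilon_k$. Start from $\log\sum_{\epsilon\in\{\pm1\}^n}e^{\epsilon\cdot Y+O(\epsilon)}$ and integrate out the increments, last first, by $X\mapsto m^{-1}\log Ee^{mX}$. If $\Psi$ is the result, then
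$$f_N(Q)\le\Psi-\sum_{j<k}\lambda_{jk}Q_{jk}-\sum_{j,k}\frac1{4\beta_j\beta_k}\int m\,d(\Sigma_{jk}^2). \tag{5}$$
Continuous levels are obtained by approximation. We shall use three properties of this recursion.

* Independent groups of fields may be interleaved in order of level. When $O=0$ their contributions add.
* If $k$ replicas at one temperature share a field at level $x/k$, they contribute as $k$ independent replicas do, because $k\Phi$ solves (1) with $x/k$.
* Each step tilts the law of its increment by $e^{mX}$. Let $E^0$ be the resulting law of the fields and spins. Since $m\le1$, adding a term $\Xi$ to the exponent raises $\Psi$ by at most $\log E^0e^{\Xi}$.

Both $F$ and $\log Z(Q)$ are $C\sqrt N$-Lipschitz in $g$, and there are polynomially many $Q$. Gaussian concentration and (F2) therefore give the following, for $n\le3$ and large $N$. Suppose that $f_N(Q)\le\sum_jP(\beta_j)-\gamma$ on a set $\mathcal Q$, with $\gamma\ge N^{-1/4}$. Then
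$$\Big(\bigotimes_jG_{\beta_j}\Big)(\mathcal Q)\le e^{-N\gamma/2}\quad\text{outside an event of probability }e^{-cN\gamma^2}. \tag{6}$$

We need two bounds of this type.

**Proposition 2.** *Take three replicas at the same $\beta\in V$. Let $2u_0\le\varrho\le8u_0$ and $0<\delta\le u_0$. If $Q_{12},Q_{23}\ge\varrho$ and $Q_{13}\le\varrho-\delta$, then $f_N(Q)\le3P(\beta)-c\delta^{24}$.*

**Proposition 3.** *Take two replicas at $\beta_0$ and $\beta_0+\Delta$, with $\Delta$ small. If $Q_{12}\in[u_0,5u_0]$, then $f_N(Q)\le P(\beta_0)+P(\beta_0+\Delta)-c\Delta^2$.*

These are forms of the replica predictions of Franz, Parisi and Virasoro [15] and of Rizzo and Crisanti [6]. They serve here only as tools, and the exponent $24$ is not meant to be optimal.

### Conditioning on the spins

Sample $\sigma^j\sim G_{\beta_j}$ independently given $g$. Conditionally on the spins, the density of $g$ is proportional to
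$$\exp\Big(-\tfrac12|g|^2+\sum_j\big[\beta_jH(\sigma^j)-F(\beta_j)\big]\Big). \tag{7}$$
Since $F$ is convex in $g$, this density is strongly log-concave, as noted and exploited in [3]. It therefore has the following properties [16].

* It satisfies the Poincaré inequality and Gaussian concentration with constant $1$.
* It satisfies the transport inequality $W_2^2\le2\,\mathrm{KL}$.
* A tilt by $e^{w\cdot g}$ moves the mean of an $L$-Lipschitz function by at most $L|w|$.

We shall also use the gauge symmetry $(g_{ij},\sigma_i)\mapsto(e_ie_jg_{ij},e_i\sigma_i)$, $e_i=\pm1$.

## 3. The fluctuations of the internal energy

To prove (a), apply the Poincaré inequality to (7) with one replica. This gives $\operatorname{Var}(H(\sigma)\mid\sigma)\le(N-1)/2$. By gauge symmetry the conditional law of $H(\sigma)$ does not depend on $\sigma$, so the same bound holds without conditioning. Since $U=E[H(\sigma)\mid g]$, (a) follows.

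We turn to (b). Call $\beta$ and $\beta'$ *linked* if $E\,G_\beta\otimes G_{\beta'}(R\ge8u_0)\ge c_1/8$. The first step is a converse to the Poincaré inequality, in the spirit of Chatterjee's relation between chaos and variance [17].

**Lemma 4.** *There is $b>0$ such that, for large $N$, $\beta$ and $\beta'$ are linked whenever $0\le\beta'-\beta\le N^{-1/4}$ and $\int_\beta^{\beta'}E|U-EU|\le b$.*

*Proof.* Put $D=F(\beta')-F(\beta)$, so that $E|D-ED|\le b$. Let $g'$ be an independent copy of $g$, and set
$$\theta=N^{-1/2},\qquad X=D(g\cos\theta+g'\sin\theta)-D(g).$$
Then $E|X|\le2b$. Along this rotation the velocity is a standard Gaussian vector independent of the position, and $|\nabla D|\le C\sqrt N$. Hence $EX^4\le C$, and Hölder's inequality gives $EX^2\le Cb^{2/3}$.

Let $d_n$ be the squared norm of the $n$th Hermite component of $D$. Then
$$EX^2=2\sum_n(1-\cos^n\theta)d_n,\qquad E|\nabla D|^2=\sum_n nd_n,\qquad \sum_n n(n-1)d_n=E|\nabla^2D|^2\le CN^2 .$$
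Splitting the middle sum at $n=\Lambda N$, with $\Lambda\ge2$, gives
$$E|\nabla D|^2\le N(C_\Lambda b^{2/3}+C/\Lambda).$$
Now $\nabla D=\sqrt N(\beta'\langle\phi\rangle_{\beta'}-\beta\langle\phi\rangle_\beta)$. Choosing $\Lambda$ large and then $b$ small makes $E|\langle\phi\rangle_{\beta'}-\langle\phi\rangle_\beta|^2$ as small as we wish. The mean of $R^2$ between the two temperatures is then at least $c_1/2$. Since $(8u_0)^2=c_1/4$ and the law of $R$ is symmetric, $\beta$ and $\beta'$ are linked. ∎

**A chain of states.** Fix a small $\Delta$, and constants $L\ge A\ge1$ to be chosen. Suppose that for infinitely many $N$
$$\int_{\beta_0}^{\beta_0+\Delta}E|U-EU|\,d\beta\le b\Delta\sqrt N/L. \tag{8}$$
Cut the interval into steps of length at most $L/\sqrt N$, on each of which the integral is at most $b$. After further subdivision the number $K$ of steps is a power of two, with
$$\Delta\sqrt N/L\le K\le6\Delta\sqrt N/L .$$
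By Lemma 4, consecutive endpoints $\beta_j,\beta_{j+1}$ are linked.

The *link law* is the law of $(g,\sigma,\sigma')$, with $\sigma\sim G_{\beta_j}$ and $\sigma'\sim G_{\beta_{j+1}}$, conditioned on $R(\sigma,\sigma')\ge8u_0$. Its marginals $(g,\sigma)$ and $(g,\sigma')$ have density at most $8/c_1$ with respect to the equilibrium laws. By gauge symmetry the spin configuration is uniform under all of these laws. The transport inequality therefore couples each marginal to equilibrium, keeping the spins fixed and moving $g$ by at most $C$ in $L^2$.

We use these couplings to build a Markov chain $(g_j,\sigma_j)$, $0\le j\le K$, whose $j$th term is in equilibrium at $\beta_j$. One step consists of three moves.

1. Move $g_j$ to $\tilde g_j$, so that $(\tilde g_j,\sigma_j)$ has the first marginal of the link law.
2. Draw $\sigma_{j+1}$ from $G_{\tilde g_j,\beta_{j+1}}$, conditioned on $R(\sigma_j,\sigma_{j+1})\ge8u_0$.
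3. Move $\tilde g_j$ to $g_{j+1}$, so that $(g_{j+1},\sigma_{j+1})$ is in equilibrium.

Let $p_j$ be the Gibbs weight of the conditioning event in the second move. The link law is biased by $p_j$, so $p_j\le e^{-\sqrt N}$ has probability at most $Ce^{-\sqrt N}$. We discard these events, and the exponentially unlikely events $\max|H_{g_j}|>CN$.

Put $\theta_i=(2^i/K)^{1/4}$ for $1\le i\le\log_2K$. There are $\theta_i^{-4}$ dyadic blocks of $2^i$ steps. In each of them, the total distance travelled by the couplings has $L^2$ norm at most $CK\theta_i^4$. By Chebyshev's inequality and a union bound,
$$\text{in every such block, this distance is at most }AK\theta_i, \tag{9}$$
except with probability $CA^{-2}\sum_i\theta_i^2\le CA^{-2}$.

Consider a block of $2^i$ steps starting at $a$, and an index $j>a$ in it. Changing $g$ and $\beta$ changes each Gibbs weight by a factor at most $\exp(C\sqrt N|\delta g|+CN|\delta\beta|)$. Suppose that (9) has not failed before $\sigma_j$ is drawn. Then the law of $\sigma_j$ given the whole past is at most $G_{g_a,\beta_a}$ times
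$$\exp\big(\sqrt N+C\sqrt N\,AK\theta_i+CN\Delta\theta_i^4\big)\le\exp(C_1N\Delta\theta_i). \tag{10}$$
Here we used $L\ge A$ and $\theta_i\ge N^{-1/8}$. The constant $C_1$ does not depend on $A$, $L$ or $\Delta$.

**The overlap survives along the chain.** We use the doubling argument familiar from hyperbolic geometry. Define $\delta_i$ by $c\delta_i^{24}=6C_1\Delta\theta_i$, with $c$ from Proposition 2. Then $\sum_i\delta_i\le C\Delta^{1/24}$, which is at most $u_0$ for small $\Delta$.

Given $g_a$, and outside the bad events, the first, middle and last configurations of a block have a joint law at most $e^{2C_1N\Delta\theta_i}G_{g_a,\beta_a}^{\otimes3}$, by (10). The couplings $g_a$ are standard Gaussian. By Proposition 2 and (6), a violation of ultrametricity by $\delta_i$ at a given $\varrho$ has Gibbs weight at most $e^{-3C_1N\Delta\theta_i}$. So the probability of such a violation in the block is smaller than any power of $N$.

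Induction on $i$ now shows that the two ends of every block of $2^i$ steps have overlap at least $8u_0-\delta_1-\dots-\delta_i$. In particular
$$R(\sigma_0,\sigma_K)\ge7u_0$$
with probability at least $1-CA^{-2}-o(1)$.

**The contradiction.** Draw one more sample $\xi\sim G_{g_0,\beta_0}$, independently of the chain given $g_0$. By (F1) and (F3), $R(\xi,\sigma_0)\in[2u_0,3u_0]$ with probability at least some $c_2>0$. Choose $A$ so that $CA^{-2}\le c_2/4$.

The argument just given also applies to the triple $(\xi,\sigma_0,\sigma_K)$. Taking $\varrho=2u_0$, with $\sigma_0$ in the middle, gives $R(\xi,\sigma_K)\ge u_0$. Taking $\varrho=5u_0$, with $\sigma_K$ in the middle, shows that $R(\xi,\sigma_K)\ge5u_0$ would force $R(\xi,\sigma_0)\ge4u_0$. Hence, with probability at least $c_2/2$, none of the bad events occurs and $R(\xi,\sigma_K)\in[u_0,5u_0]$.

On the other hand, outside the bad events the law of $(\xi,\sigma_K)$ given $g_0$ is at most
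$$\exp\big(\sqrt N+CAN\Delta/L\big)\;G_{g_0,\beta_0}\otimes G_{g_0,\beta_0+\Delta}.$$
This is (10) without the change of temperature. By Proposition 3 and (6), the product measure gives weight at most $e^{-cN\Delta^2}$ to $R\in[u_0,5u_0]$, with probability tending to one. Taking $L=C'A/\Delta$ with $C'$ large, we reach a contradiction.

So (8) fails for all large $N$. Its right side is a constant times $\Delta^2\sqrt N$, which proves (b). ∎

## 4. The cost of violating ultrametricity

In this section all replicas are at the same $\beta\in V$, and we drop the subscript $\beta$. We first treat small perturbations of a triangle in which one overlap is larger than the other two.

**Lemma 5.** *Let $0<D\le u_0$. Suppose that $Q_{12}=q\ge u_0$, $Q_{13}=r+\eta$ and $Q_{23}=r-\eta$, where $|r|\le\min(q-D,8u_0)$ and $|\eta|\le cD^5$. Then $f_N(Q)\le3P-cD^2\eta^2$.*

*Proof.* By symmetry we may take $r\ge0$ and $\eta>0$. Put $s=\beta^2q$.

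We first dispose of $q$ close to $1$. Let replicas 1 and 2 share a field at level $x/2$ up to time $s$, and optimize over $\lambda_{12}$. Then (5) bounds their free energy by $2P-(q-EM_s^2)^2/2$. Since $EM_s^2\le E\tanh^2X_S\le1-c$, this settles the case $q\ge1-c/2$.

For the other values of $q$, write $r,\eta,D$ for $\beta^2r,\beta^2\eta,\beta^2D$, and put $\ell=\eta^{4/5}$.

*The fields.* Suppose that $r\ge\ell$. Define
$$a(t)=\eta\,(1-|t-r|/\ell)_+,\qquad v=\int a'^2=2\eta^{6/5},\qquad s'=s+v .$$
Let $Y$ be a Brownian motion on $[0,s']$, and let $Z_t=\int_0^ta'\,dY$. Replicas 1 and 2 receive the fields $Y+Z$ and $Y-Z$. Replica 3 receives $Y$ up to time $r$. The level is $x/3$ before $r$ and $x/2$ afterwards.

Replica 3 continues alone from variance $r$, and replicas 1 and 2 continue alone from variance $s'+v$, all at level $x$. The final covariances are $\Sigma_{12}=s$, $\Sigma_{13}=r+\eta$ and $\Sigma_{23}=r-\eta$, as required. We take
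$$O=\lambda_1(\epsilon_1-\epsilon_2)\epsilon_3+\lambda_2\epsilon_1\epsilon_2 .$$

Below, $Y$ and $Z$ without an argument are evaluated at $s'$. Define
$$\Xi=\Phi(s'+v,Y+Z)+\Phi(s'+v,Y-Z)-2\Phi(s',Y).$$
With $\Xi$ subtracted from the exponent and $O$ omitted, the recursion gives exactly $3\Phi(0,0)$. Under its tilted law $E^0$, the path $Y$ is the Parisi diffusion. The spins are conditionally independent given this path, with means $\Phi'(s'+v,Y\pm Z)$ and $\Phi'(r,Y_r)$.

The variable $Z$ is sub-Gaussian on the scale $\sqrt v$, and $|\Xi|\le Z^2+Cv$. Hence
$$\Psi\le3\Phi(0,0)+E^0\Xi+E^0O+C(v^2+\lambda_1^2+\lambda_2^2). \tag{11}$$
Put $\bar x=\int_{s'}^{s'+v}x$ and $\Gamma=E^0\Phi'(s',Y)^2$. Taylor's formula and (1) give
$$\begin{aligned}
E^0\Xi&=E^0[(Z^2-v)\Phi''(s',Y)]-\bar x\,\Gamma+O(v^2),\\
E^0\epsilon_1\epsilon_2&=\Gamma+O(v),\\
E^0(\epsilon_1-\epsilon_2)\epsilon_3&=2E^0[Z\,\Phi''(s',Y)\,\Phi'(r,Y_r)]+O(v^{3/2}).
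\end{aligned} \tag{12}$$

*The expectations.* By Girsanov's theorem and (1), the density of the Parisi diffusion with respect to Wiener measure is
$$\exp\Big(x(s')\Phi(s',Y)-\int_0^{s'}\Phi(t,Y_t)\,dx(t)\Big).$$
Since $a(s')=0$, the Cameron–Martin formula gives, for any bounded functional $h$ of the path,
$$E^0\big[e^{\theta Z-\theta^2v/2}h(Y)\big]=E^0\Big[h(Y+\theta a)\exp\Big(-\int[\Phi(t,Y_t+\theta a(t))-\Phi(t,Y_t)]\,dx(t)\Big)\Big].$$
By Lemma 1, $dx$ has mass $O(\ell)$ on the support of $a$. Differentiating at $\theta=0$, we obtain
$$\begin{aligned}
E^0[(Z^2-v)\Phi''(s',Y)]&=O(\eta^2\ell),\\
E^0[Z\,\Phi''(s',Y)\,\Phi'(r,Y_r)]&=\eta\,E^0[\Phi''(s',Y)\,\Phi''(r,Y_r)]+O(\eta\ell).
\end{aligned} \tag{13}$$
By (3), (4) and Lemma 1,
$$\beta^{-2}-E^0[\Phi''(s',Y)\Phi''(r,Y_r)]=\int_r^{s'}x(t)\,E^0[\Phi''(r,Y_r)\Phi''(t,Y_t)^2]\,dt\ge cD. \tag{14}$$

*The last term of (5).* Let $w(t)=\int_0^ta'^2$. Up to terms which do not change with $t$, the shared fields contribute to $\sum_{j,k}\Sigma_{jk}^2$ the amounts
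$$9t^2+12a^2+4w^2\quad(t<r),\qquad 4t^2+8a^2+4w^2\quad(t>r).$$
After multiplication by the levels, the terms in $a$ combine to $4\int x\,d(a^2)=O(\eta^2\ell)$. The terms in $w$ are $O(v^2)$. Replicas 1 and 2 skip the variances between $s'$ and $s'+v$. The sum subtracted in (5) therefore equals
$$\frac3{2\beta^2}\int_0^{\beta^2}t\,x\,dt-\frac{\bar x\,s}{\beta^2}+O(\eta^2\ell+v^2).$$

We choose $\lambda_2=\bar x$, which cancels all terms proportional to $\Gamma-s/\beta^2$. For $0\le\lambda_1\le\eta$, (5) and (11)–(14) then give
$$f_N(Q)\le3P-cD\eta\lambda_1+C\lambda_1^2+C\eta^{12/5}. \tag{15}$$
Take $\lambda_1$ to be a small multiple of $D\eta$. Since $\eta\le cD^5$, the lemma follows.

*The case $r<\ell$.* Replace everything before time $2\ell$ by one Gaussian step at level $0$. In it, draw $Y_{2\ell}$ and the field $Y^{(3)}$ of replica 3 with variances $2\ell$ and covariance $r$. Let $Z$ be the multiple of $Y^{(3)}-rY_{2\ell}/(2\ell)$ whose covariance with $Y^{(3)}$ is $\eta$. It is independent of $Y$, and its variance $v$ is at most $\eta^{6/5}$. The rest of the construction is unchanged.

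Setting $x=0$ on $[0,2\ell]$ changes the functional in (2) by at most $C\int_0^{2\ell}t\,x\,dt=O(\eta^{12/5})$. In (12) and (13), the point $(r,Y_r)$ is replaced by $(2\ell,Y^{(3)})$. The first expectation in (13) now vanishes, and the second identity is exact by Gaussian integration by parts. The left side of (14) is at least $c$, because $\Phi''$ at time $2\ell$ is $1/\beta+O(\sqrt\ell)$ in mean square, while by (3) its mean falls by at least $c$ before time $s'$. So (15) holds again. ∎

**Proof of Proposition 2.** Put $D=\delta/5$ and $u=Q_{13}$. Suppose that $f_N(Q)\ge3P-\gamma$, where $\gamma$ is a small multiple of $D^{24}$. The same inequality then holds at all multiples of $N$, along which we let $N\to\infty$. By (F2) and Jensen's inequality, $E\,G^{\otimes3}(Q)\ge e^{-\gamma N}$.

*Embedding the triple in an equilibrium sample.* There are two cases.

* If $|u|<\varrho$, condition on a pair $(\sigma^1,\sigma^3)$ with overlap $u$.
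* If $u\le-\varrho$, condition on $\sigma^1$ only.

Let $W(g)\le0$ be the logarithm of the Gibbs weight of the completions to a triple with overlaps $Q$. It is $C\sqrt N$-Lipschitz. By gauge and permutation symmetry, its conditional law does not depend on the choice of the conditioned spins, and the conditional mean of $e^W$ is at least $e^{-\gamma N}$. Thus $W\ge-2\gamma N$ has conditional probability at least $e^{-\gamma N}/2$. Concentration under (7) shows that the conditional mean of $W$ is at least $-C\sqrt\gamma N$.

In the first case, a pair with overlap within $\gamma$ of $u$ is turned into one with overlap $u$ by flipping at most $\gamma N$ spins of $\sigma^3$. This tilts (7) by a vector of length $C\sqrt{\gamma N}$. The bound on the mean of $W$ therefore remains true when we condition on the original pair and complete the flipped one.

Now draw the conditioned configurations from equilibrium. In the first case we require $|R(\sigma^1,\sigma^3)-u|\le\gamma$, an event whose probability has a positive limit by (F1) and (F3). Draw the rest of the triple from the Gibbs measure restricted to the completions. Finally, draw independent Gibbs samples $\xi^1,\xi^2,\dots$.

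With probability tending to one, $W\ge-C\sqrt\gamma N$. On this event any three of our configurations have a law at most $e^{C\sqrt\gamma N}G^{\otimes3}$. Put
$$\eta_0=cD^5,\qquad\eta_1=C\gamma^{1/4}/D,$$
so that $\eta_1<\eta_0/2$ by the choice of $\gamma$. By (6), with probability tending to one a given triple avoids the configurations of Lemma 5 with $\eta_1\le|\eta|\le\eta_0$.

Pass to a subsequential limit of the overlap array, and realize it by unit vectors in a Hilbert space. Almost surely, every triple avoids the interior of this forbidden set, even after changes of sign. Also $\sigma^1\cdot\sigma^2\ge\varrho$ and $\sigma^2\cdot\sigma^3\ge\varrho-2\gamma$.

*A continuity argument.* Choose the signs of the $\xi^k$ so that $t_k=\xi^k\cdot\sigma^1\ge0$. By (F3) and the conditional Borel–Cantelli lemma, the $t_k$ are dense in $[0,q_\beta]$. Ultrametricity gives $\xi^k\cdot\xi^l=\min(t_k,t_l)$ when $t_k\ne t_l$.

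Along distinct values $t_k\to t$, any two weak cluster points of the $\xi^k$ have inner product $t$, so they coincide. Call the weak limit $w(t)$. Then
$$|w(t)-w(t')|^2=|t-t'|,\qquad w(0)=0,\qquad w(t)\cdot\sigma^1=t .$$

Let $t_*=\varrho-3D$. Take two of the vectors $\pm\sigma^j$, say $\sigma$ and $\sigma'$, with $\sigma\cdot\sigma'\ge\varrho-2\gamma$. Suppose that $|w(t)\cdot\sigma-t|\le2\eta_1$ on $[0,t_*]$. The function
$$h(t)=\tfrac12\,w(t)\cdot(\sigma-\sigma')$$
is continuous and vanishes at $0$. If $\eta_1<|h(t)|<\eta_0$ for some $t\le t_*$, then some triple $(\sigma,\sigma',\xi^k)$ lies in the interior of the forbidden set. Hence $|h|\le\eta_1$ throughout $[0,t_*]$.

Apply this to $(\sigma^1,\sigma^2)$ and then to $(\sigma^2,\sigma^3)$. We obtain
$$w(t_*)\cdot\sigma^3\ge t_*-4\eta_1>\varrho-4D>0 .$$
In the first case, (F3) gives $w(t_*)\cdot\sigma^3\le\max(u+\gamma,0)<\varrho-4D$. In the second case, the continuity argument applied to $(\sigma^1,-\sigma^3)$ gives $w(t_*)\cdot\sigma^3<0$. Each is a contradiction. ∎

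## 5. The cost of an overlap between two temperatures

We now prove Proposition 3. Write $\beta_1=\beta_0$, $\beta_2=\beta_0+\Delta$, $x_j=x_{\beta_j}$, $\Phi_j=\Phi_{\beta_j}$ and $T_0=\beta_1\beta_2Q_{12}$. The two replicas will share one Brownian motion, run at slightly different speeds.

**The choice of speeds.** Put $x=x_2$, $\Omega(t)=\int_t^{T_0}x$ and $f=2(\beta_2x_1/\beta_1-x_2)$. By Lemma 1, $f=O(\Delta)$ and $c(T_0-t)\le\Omega(t)\le T_0-t$. Consider
$$a'(t)=\Omega(t)^{-2}\int_t^{T_0}\Omega\,(f-2x'a),\qquad a(0)=0. \tag{16}$$
The right side is bounded by $C\sup_{[t,T_0]}(|f|+|a|)$. So the equation has a unique backward solution for each value of $a(T_0)$.

The homogeneous solution with $a(T_0)=1$ is at least $1$ everywhere, since $x'\ge0$. Adding a multiple of it to the solution with $a(T_0)=0$, we can arrange that $a(0)=0$. This gives a solution of (16) with $|a|+|a'|\le C\Delta$, and with $|a''|\le C\Delta$ on $[0,T_0/2]$. Differentiation shows that
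$$\Omega a'+\int_t^{T_0}(xa'+2x'a-f)=0. \tag{17}$$

Extend $a$ as a constant beyond $T_0$, and put
$$s_1(t)=t,\qquad s_2(t)=t+a(t),\qquad b_j=\sqrt{s_j'},\qquad v_j=b_j/\beta_j .$$
From now on $x_j$ and $\Phi_j$ are evaluated at time $s_j(t)$. Choose $T=T_0+O(\Delta)$ with $\int_0^Tb_2=T_0$. Taylor's formula, Lemma 1 and (17) give
$$v_1(t)\int_t^Tx_1b_1-v_2(t)\int_t^Tx_2b_2=O(\Delta^2). \tag{18}$$

In (5) we take $O=0$. On $[0,T]$ we use the fields $\int b_j\,dB$, at level $m=(x_1+x_2)/4$. After time $T$, each replica continues alone at its own level $x_j$.

**Comparison with two uncoupled replicas.** This step adapts the verification argument of Auffinger and Chen [9]. Let $\Psi(t,y)$ be the value of the recursion at time $t$. The tilted fields obey
$$dY_j=b_j(dB+mh\,dt),\qquad h=b_1M_1+b_2M_2,\qquad M=\nabla\Psi(t,Y).$$
Here $M$ is a martingale with $M(0)=0$ and $M_j(T)=\Phi_j'(Y_j(T))$. By Itô's formula,
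$$\Psi=E\sum_j\Phi_j(Y_j(T))-\tfrac12E\int_0^Tmh^2 .$$

Define $\tilde Y_j=\int b_j(dB+x_jb_jM_j\,dt)$ and $\tilde M_j=\Phi_j'(\tilde Y_j)$. Itô's formula and (1) give
$$E\Phi_j(\tilde Y_j(T))=\Phi_j(0,0)+\tfrac12E\int_0^Tx_jb_j^2\big[M_j^2-(M_j-\tilde M_j)^2\big].$$
Since $0<\Phi_j''\le1$, at time $T$ we have
$$\Phi_j(Y_j)\le\Phi_j(\tilde Y_j)+M_j(Y_j-\tilde Y_j)-\tfrac12(M_j-\tilde M_j)^2 .$$
By the martingale property, the middle term has mean $E\int_0^Tb_jM_j(mh-x_jb_jM_j)$. Combining these relations with (5), we find
$$f_N(Q)\le P(\beta_1)+P(\beta_2)-\mathcal D-\frac12\int_0^T\sum_{j,k}\Pi_{jk}\Big(EM_jM_k-\int_0^tv_jv_k\Big)dt, \tag{19}$$
where $\Pi_{jk}=x_jb_j^2\delta_{jk}-mb_jb_k$ and
$$\mathcal D=\frac12\sum_jE\Big[(M_j-\tilde M_j)^2(T)+\int_0^Tx_jb_j^2(M_j-\tilde M_j)^2\Big].$$

Let $X_j=\int b_j(dB+x_jb_j\Phi_j'(X_j)\,dt)$ be the Parisi diffusion at $\beta_j$, run on the clock $s_j$. Gronwall's lemma gives $E(\tilde Y_j-X_j)^2(T)\le C\mathcal D$, and hence $E(M_j-\Phi_j'(X_j))^2(T)\le C\mathcal D$. Write
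$$dM_j=v_j\zeta_j\,dB,\qquad\zeta_j^*=\beta_j\Phi_j''(X_j).$$
The Itô isometry and (4) give
$$\int_0^TE(\zeta_j-\zeta_j^*)^2\le C\mathcal D,\qquad E\zeta_j^{*2}=1. \tag{20}$$

**The sign of the remainder.** Put
$$\kappa_j(t)=v_j(t)^2\int_t^T\Pi_{jj},\qquad\kappa_0(t)=v_1(t)v_2(t)\int_t^Tmb_1b_2 .$$
By Fubini's theorem, the integral in (19) equals
$$\int_0^T\Big[\kappa_0\,E(\zeta_1-\zeta_2)^2+\sum_{j=1,2}(\kappa_j-\kappa_0)(E\zeta_j^2-1)\Big]dt .$$
We have $\kappa_0\ge0$ everywhere, and $\kappa_0\ge c$ on $[0,T_0/2]$.

Fix $t$, and let $w_j=v_j(t)\,b_j$ as a function of the integration variable. Then
$$\kappa_j-\kappa_0=v_j(t)\int_t^Tb_j\big[w_jx_j-m(w_1+w_2)\big].$$
The bracket equals
$$\pm\tfrac12(w_1x_1-w_2x_2)+\tfrac14(x_1-x_2)(w_1-w_2).$$
Its first term is $O(\Delta)$, its second is $O(\Delta^2)$, and $b_j=1+O(\Delta)$. So (18) shows that $\kappa_j-\kappa_0=O(\Delta^2)$.

By (20), the terms containing $\kappa_j-\kappa_0$ are at most $C\Delta^2(\sqrt{\mathcal D}+\mathcal D)\le\mathcal D/2+C\Delta^4$ in absolute value. Using (20) once more,
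$$f_N(Q)\le P(\beta_1)+P(\beta_2)-c\int_0^{T_0/2}E(\zeta_1^*-\zeta_2^*)^2\,dt+C\Delta^4 .$$
In Appendix B we show that
$$\int_0^{T_0/2}E(\zeta_1^*-\zeta_2^*)^2\,dt\ge c\Delta^2. \tag{21}$$
This proves Proposition 3. ∎

## 6. Discussion

The argument of [2] assigns the same fluctuation exponent to $F$ and to its temperature derivative. The theorem shows that their exponents are $1/6$ and $1/2$. The picture suggested by the proof is that the dominant states are replaced every time $\beta$ moves by about $N^{-1/2}$. Each replacement changes $F$ by an amount of order one, which is invisible on the scale $N^{1/6}$, but changes $U$ by an amount of order $N^{1/2}$.

The constant in (b) is not explicit, and the smallness of the cost found in [6] suggests that it is tiny. The theorem therefore need not conflict with the data of [2], which stop at $N=4096$.

Our lower bound is an average over temperature. We expect $\operatorname{Var}U/N$ to have a positive limit at each fixed $\beta>1$, but we have not proved this. Nor have we treated the binary couplings used in the simulations.

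## Appendix A. The temperature dependence of the Parisi solution

We prove Lemma 1. Let $E_{s,y}$ refer to the diffusion started from $y$ at time $s$. Its drift is bounded, and so are its derivatives with respect to $y$, with $\partial_yX\ge1$. Differentiating $\Phi'(s,y)=E_{s,y}\tanh X_S$ gives the two-sided bound on $\Phi''$. Also $q_\beta\le E\tanh^2X_S\le1-c$. For small $V$, each of $x_1=x_{\beta_1}$ and $x_2=x_{\beta_2}$ is therefore admissible in (2) at both temperatures.

**A weak estimate.** Put $\delta x=x_2-x_1$ and $\chi(s)=\int_s^S\delta x$. Let $X$ and $M$ belong to $x_1$, and set
$$I=\int_0^S\delta x\,M\,ds=\int_0^S\chi\,dM,\qquad |I|\le S .$$
The control representation [9] states that
$$\Phi^x(0,0)\ge E\Big[\log2\cosh\Big(B_S+\int_0^S xM\Big)-\frac12\int_0^S xM^2\Big],$$
with equality for $x=x_1$. Expanding $\log\cosh(X_S+I)$ to second order gives
$$\Phi^{x_2}(0,0)-\Phi^{x_1}(0,0)\ge\frac12\int\delta x\,EM^2+c\,E[I^2\operatorname{sech}^2X_S].$$

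The first-order optimality of $x_1$ bounds the first term on the right below by $(2\beta_1^2)^{-1}\int s\,\delta x$. The optimality of $x_2$ bounds the left side above by $(2\beta_2^2)^{-1}\int s\,\delta x$. Since $\int s\,\delta x=\int\chi$, we obtain
$$E[I^2\operatorname{sech}^2X_S]\le C\Delta\|\chi\|_2 .$$
Moreover $EI^2\ge c\|\chi\|_2^2$ and $EI^4\le C\|\chi\|_2^4$, while Hölder's inequality gives
$$EI^2\le\big(E[I^2\operatorname{sech}^2X_S]\big)^{1/2}(EI^4)^{1/4}(E\cosh^4X_S)^{1/4}.$$
Hence $\|\chi\|_2\le C\Delta$.

Since the $x_\beta$ are monotone, they are therefore continuous in $\beta$ in $L^1$. With (F1), this gives $\beta^2q_\beta>s_0$ and $x_\beta(u_0/2)\ge c$ on a small $V$.

**Regularity in time.** Let $p$ be a polynomial in the $y$-derivatives of $\Phi$. By Itô's formula, $\frac{d}{ds}Ep=Ep_1+xEp_2$, where $p_1,p_2$ are polynomials of the same kind. The denominator in (4) is at least $2\beta^{-3}$. So (4) shows first that $x_\beta$ is uniformly Lipschitz on $[0,s_0]$, and then that its derivative is.

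**Pointwise estimates.** Along the segment $x_1+\theta\,\delta x$, the Feynman–Kac formula and an integration by parts in time give
$$\partial_\theta\Phi(s,y)=\frac12\int_s^S\delta x(t)\,E_{s,y}M_t^2\,dt=\frac12\chi(s)\Phi'(s,y)^2+\frac12\int_s^S\chi(t)\,E_{s,y}\Phi''(t,X_t)^2\,dt .$$
Each $y$-derivative of this expression is at most $C(|\chi(s)|+\Delta)$ in absolute value. The first derivative carries an extra factor $\operatorname{sech}^2y$, since every term in it contains $\Phi''$.

Drive the two Parisi diffusions $X^1,X^2$ with the same noise. Then
$$X_s^2-X_s^1=\int_0^s(\chi(t)-\chi(s))\,dM_t+\int_0^sx_2\big[\Phi_2'(t,X_t^2)-\Phi_1'(t,X_t^1)\big]dt .$$
By Gronwall's lemma its $L^2$ norm is at most $C(|\chi(s)|+\Delta)$. Formula (4) now gives
$$|\chi'(s)|=|\delta x(s)|\le C(|\chi(s)|+\Delta)\qquad(s\le s_0).$$
So the values of $|\chi|+\Delta$ on $[0,s_0]$ are comparable to one another. Since $\|\chi\|_2\le C\Delta$, they are all $O(\Delta)$. The remaining claims follow. ∎

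## Appendix B. The local susceptibilities at two temperatures

We prove (21). As in the chaos argument of [8], the behaviour at large fields is used. Put $b=b_2(0)=1+O(\Delta)$, and define
$$h_t(y)=\beta_2\Phi_2''(t,by)-\beta_1\Phi_1''(t,y),$$
where both functions are now evaluated at the same time $t$.

**The function $h_0$ is of size $\Delta$.** Let $n_1(y)=\Phi_1'(0,y)$, $n_2(y)=\Phi_2'(0,by)$ and $k=\beta_2/(\beta_1b)-1$. Then
$$\frac1{\beta_1}\int_0^yh_0=k\,n_2(y)+n_2(y)-n_1(y),\qquad \Delta\le C(|k|+|b-1|). \tag{22}$$
By Lemma 1, for some $y'$ between $y$ and $by$,
$$n_2(y)-n_1(y)=(b-1)\,y\,\Phi_2''(0,y')+O(\Delta\operatorname{sech}^2y). \tag{23}$$

Suppose that $|h_0|\le\varepsilon\Delta$ on $[0,y_1]$, where $y_1$ is large. Put $\omega=y_1(\varepsilon+e^{-y_1})$. At $y=y_1$, (22) and (23) give $|k|\le C\omega\Delta$. If $\omega$ is small, it follows that $|b-1|\ge c\Delta$.

Then (23) gives $|n_2-n_1|(y_0)\ge\Delta\operatorname{sech}^2y_0$, for a large constant $y_0$ independent of $y_1$ and for small $\Delta$. But if $y_0\le y_1$, (22) gives $|n_2-n_1|(y_0)\le C\omega\Delta$. This is a contradiction once $y_1$ is a large constant and $\varepsilon$ a small one.

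So $|h_0|\ge\varepsilon\Delta$ somewhere in $[0,y_1]$. By Lemma 1, $|h_0'|\le C\Delta$ on bounded sets. Hence $|h_0|\ge c\Delta$ on a subinterval $J\subset[0,y_1]$ of length at least $c$.

**Short times.** Let $t\le T_0/2$, and work on the event $\sup_{[0,t]}|B|\le y_1+1$. Then $X_1(t)=B_t+O(t)$. Since $|b_2'|\le C\Delta$, integration by parts gives
$$\int_0^t(b_2-b)\,dB=O(\Delta t).$$
Lemma 1 and Gronwall's lemma then give $X_2(t)-bX_1(t)=O(\Delta t)$. Also $s_2(t)-t=O(\Delta t)$, and (1) with Lemma 1 shows that $\partial_th_t=O(\Delta)$ on bounded sets. Altogether,
$$\zeta_2^*(t)-\zeta_1^*(t)=h_0(B_t)+O(\Delta t).$$

Choose a small constant $\tau$. For $t\in[\tau/2,\tau]$, the event above and the event $B_t\in J$ occur together with probability at least $c$. On their intersection $|\zeta_2^*-\zeta_1^*|\ge c\Delta$. This proves (21). ∎
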